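\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{exm}{Example}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\blank}{\square}
\newcommand{\lm}{\triangleright}

\title[Undecidability of rational points on surfaces]{Undecidability of rational points on surfaces over a global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a global function field whose constant field has sufficiently large degree over the prime field, we show that no algorithm decides whether a regular projective surface has a rational point. Hilbert's tenth problem over such a field is undecidable already for polynomials of bounded degree in three unknowns. As a corollary, the local-global principles which are known or expected for curves have no counterpart for these surfaces: no obstruction that can be verified in finite time accounts for all of those without rational points.
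\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Throughout, $K$ is a global function field of characteristic $p$, its field of constants is $k$, and $d=[k:\F_p]$. We write $\Omega_K$ for the set of places of $K$, and $K_v$ for the completion at $v$. The \emph{Brauer set} of a projective $K$-variety $X$ is the part of $\prod_{v\in\Omega_K}X(K_v)$ orthogonal to $\Br X$. The field $K$ is fixed, and algorithms may depend on it.

One would like to find $X(K)$ inside the product of local points by conditions that can be checked. For a closed subvariety $X$ of a semi-abelian variety and a finitely generated group $H$ of global points, the model statement is
\begin{equation}\label{adelic}
\prod_{v\in\Omega_K}X(K_v)\cap\overline H=X(K)\cap H.
\end{equation}
Poonen and Voloch \cite{PV} proved it for a large class of subvarieties of abelian varieties without isotrivial quotients, and Sun \cite{Sun} proved it, under a condition on $X$, when the ambient group is isogenous to an isotrivial one. Creutz and Voloch \cite{CV} later showed that the Brauer set of every non-isotrivial smooth projective curve of genus at least two consists of its rational points; see also \cite{Creutz}. An empty Brauer set can be recognized in finite time, so such a theorem yields an algorithm for the existence of rational points. The same is expected for all curves; in genus one it would follow from the finiteness of Tate-Shafarevich groups.

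There is no such algorithm for all varieties, by the work of Pheidas, Videla, Shlapentokh and Eisentr\"ager \cite{Phe,Vid,Shl,Eis} on Hilbert's tenth problem over $K$. So there is a least dimension in which every effective local-global principle fails. Those proofs use many auxiliary unknowns and do not locate it. The corresponding question in characteristic zero is old: three unknowns are conjectured to suffice for undecidability over the natural numbers \cite{MR}, and the bounds recorded in \cite{ZWSun} are five unknowns over $\Z$ and $27$ over $\mathbb Q$. For Diophantine sets over global fields and the number of unknowns they require, see \cite{DDF,PaVi,Three}. We know of no earlier undecidability theorem for rational points on surfaces over a global field. We prove that the failure occurs as soon as one passes beyond curves.

\begin{thm}\label{main}
There is an absolute constant $d_0$ such that the following holds whenever $d\geq d_0$. There is a smooth affine morphism $\mathcal X\to\mathbb A^1_K$, whose fibres $X_a$ are geometrically integral surfaces, with these properties:
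\begin{enumerate}
\item No algorithm decides, given $a\in K$, whether $X_a(K)$ is empty.
\item For $a\in K$, one can compute a regular projective surface $\overline X_a$ containing $X_a$ as a dense open subset, with $\overline X_a(K)=X_a(K)$.
\end{enumerate}
In particular, no algorithm decides whether a regular, projective, geometrically integral surface over $K$ has a rational point.
\end{thm}

The theorem holds in every characteristic and every genus, and it applies to any global function field after a finite extension of constants. It has two limitations. It does not reach small constant fields, so the case of $\F_p(t)$ is left open. Also, $K$ is imperfect, and we do not claim that the projective models are smooth along the boundary.

Our surfaces are fibred over an isotrivial curve whose rational points correspond to Frobenius powers of one element $t\in K$. Sequences of this kind are what make \eqref{adelic} fail in \cite[Example 2]{Sun}. The fibres are the plane curves
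\begin{equation}\label{fibre}
y_0^P+t\,y_1^P+t^2e^P=y_0+\rho(t)\,y_1+\rho(t)^2e,
\end{equation}
where $P$ is a power of $p$, $\rho$ is an additive polynomial, and $e\in k[t]$. They are torsors under forms of the additive group, as studied in \cite{Rus,Oes}. If the powers $t^{P^j}$ are treated as independent variables, a rational point of \eqref{fibre} becomes a polynomial that is invariant under a shift and satisfies a single differential equation of order two. The main point is that additive polynomials over $k$ do not commute. This lets us choose $\rho$ so that a full turn of the shift has many eigenvalues, and the single equation splits into about $d/2$ equations prescribed in advance. We take these to be the rules of a Turing machine.

The proof has two parts. Section \ref{fibres} carries out this simulation on one fibre, and Section \ref{surfaces} assembles the fibres into a surface. They rely on Proposition \ref{points}, Proposition \ref{words} and Lemma \ref{orbit}, whose proofs are in Section \ref{pfkey}. Section \ref{surfaces} also contains the proofs of the following two corollaries, in which $d\geq d_0$.

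\begin{cor}\label{three}
There is a polynomial $F\in K[T,x,y,z]$ such that no algorithm decides, given $a\in K$, whether $F(a,x,y,z)=0$ has a solution in $K^3$.
\end{cor}

\begin{cor}\label{noobs}
Let $\mathcal O$ be any recursively enumerable set of projective $K$-surfaces, given by equations, none of which has a rational point. Then for infinitely many $a\in K$ the surface $\overline X_a$ has no rational point and does not belong to $\mathcal O$. This applies in particular to the set of regular projective surfaces with empty Brauer set.
\end{cor}

\section{Preliminaries}\label{pre}

\subsection{}\label{rings}
Fix a nonconstant $t\in K$ with $[K:k(t)]$ prime to $p$. It exists by the Riemann-Roch theorem, since $K$ has a place of degree prime to $p$. Then $K/k(t)$ is separable and $t\notin K^p$.

Let $R=k\{\tau\}$ be the twisted polynomial ring with $\tau\kappa=\kappa^p\tau$ for $\kappa\in k$. It is a domain with division with remainder, degrees and orders in $\tau$ are additive, and $\tau^d$ is central. Let $P$ be a power of $p$ with $\kappa^P=\kappa^p$ for all $\kappa\in k$. There are arbitrarily large such powers, and we shall fix one in Subsection \ref{choice}.

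Let $S=k[t_0,t_1,\ldots]$ be a polynomial ring in infinitely many variables. Let $\tau$ act on $S$ as the ring endomorphism with $\tau(\kappa)=\kappa^p$ and $\tau(t_j)=t_{j+1}$. Let $\ev:S\to k[t]$ be the $k$-algebra map with $\ev(t_j)=t^{P^j}$, so that $\ev(\tau Y)=\ev(Y)^P$. Call an element of $S$ \emph{reduced} if it has degree less than $P$ in every variable. By base $P$ expansion, $\ev$ maps the reduced elements bijectively onto $k[t]$. For $f=\sum f_j\tau^j\in R$, put
$$[f]=\sum f_jt_j\in S,\qquad f(T)=\sum f_jT^{P^j}\in k[T].$$
Then $\tau[f]=[\tau f]$ and $\ev[f]=f(t)$.

\subsection{}\label{sym}
Let $\rho\in R$ have degree $N-1\geq1$, and put
$$c=\tau\rho-1,\qquad M=R/Rc.$$
The symmetric algebra $\Sym M$ of the left $k$-vector space $M$ is the quotient of $S$ by the linear forms $[\tau^jc]$, $j\geq0$. Since $c$ has degree $N$ and constant term $-1$, both $k[t_0,\ldots,t_{N-1}]$ and $k[t_1,\ldots,t_N]$ map isomorphically onto $\Sym M$. Hence $\tau$ induces a ring automorphism of $\Sym M$.

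A linear functional $\gamma$ on $M$ defines an iterative derivation $\{\partial_\gamma^{(j)}\}_{j\geq0}$ of $\Sym M$. Namely, $Y\mapsto\sum_j(\partial_\gamma^{(j)}Y)T^j$ is the $k$-algebra map $\Sym M\to(\Sym M)[T]$ sending $w\in M$ to $w+\gamma(w)T$. Write $\partial_\gamma=\partial_\gamma^{(1)}$. For $\gamma=\sum_i\kappa_i\gamma_i$ we have
\begin{equation}\label{polar}
\partial^{(2)}_\gamma=\sum_i\kappa_i^2\,\partial^{(2)}_{\gamma_i}+\sum_{i<i'}\kappa_i\kappa_{i'}\,\partial_{\gamma_i}\partial_{\gamma_{i'}}.
\end{equation}
Let $\ell:M\to k$ send the class of $f$ to the constant term of its remainder modulo $Rc$. In the coordinates $t_0,\ldots,t_{N-1}$, the $\partial_\ell^{(j)}$ are the Hasse derivatives with respect to $t_0$. The next result is proved in Subsection \ref{pfpoints}.

\begin{prop}\label{points}
Suppose that $\rho$ has at most $n$ nonzero coefficients and that $P>2n+4$. Let $e\in k[t]$.
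\begin{enumerate}
\item If $\deg e\geq 3P^{N-2}$, then \eqref{fibre} has no solution in $K^2$.
\item Suppose $e=\ev(E)$ with $E\in k[t_0,\ldots,t_{N-2}]$ reduced. Then \eqref{fibre} has a solution in $K^2$ if and only if there is $Y\in\Sym M$ with
\begin{equation}\label{system}
\tau Y=Y,\qquad \partial_\ell^{(2)}Y=\tau E,\qquad \partial_\ell^{(j)}Y=0\ \text{ for } j\geq3.
\end{equation}
\end{enumerate}
\end{prop}

\begin{exm}
Take $\rho=\tau^{N-1}$ and $e=0$. Then $\tau$ permutes $t_0,\ldots,t_{N-1}$ cyclically, and the solutions of \eqref{system} are the invariant multilinear polynomials. Their images $y\in k[t]$ satisfy $y^P-y=(t^{P^N}-t)\,dy/dt$. This is the equation of Mills for minimal value set polynomials \cite{Mills}, where such a description by digits is known \cite{BC}. Here the variables do not interact; we shall make them interact by changing $\rho$.
\end{exm}

\subsection{}\label{wordproblem}
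Let $\Sigma$ be a finite alphabet, and let $(\lambda_r,\mu_r)$, $0\leq r<n_0$, be pairs of formal integer combinations of letters. For $L\geq4$, we regard an element of $\Sigma^{\Z/L}$ as a cyclic word with cells $0,\ldots,L-1$. Given $\Psi:\Sigma^{\Z/L}\to k$, extended multilinearly in the cells, let
$$\Psi_{r,i}:\Sigma^{(\Z/L)\setminus\{i,i+1\}}\to k\qquad(i\in\Z/L)$$
be the function obtained by inserting $\lambda_r$ in cell $i$ and $\mu_r$ in cell $i+1$. The following form of the halting problem is proved in Subsection \ref{pfwords}.

\begin{prop}\label{words}
There exist, independently of $k$,
\begin{itemize}
\item a finite alphabet $\Sigma$ containing three distinct letters $\blank,\ast,\lm$;
\item pairs $(\lambda_r,\mu_r)$, $0\leq r<n_0$, with $n_0\geq2$ and $(\lambda_0,\mu_0)=(\ast,\lm)$, in which each entry is a letter or a difference of two distinct letters, and no letter occurs in both $\lambda_r$ and $\mu_r$;
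\item a decidable set of sequences $x=(x_i)_{i\geq0}$ in $\Sigma$, called \emph{inputs}, with $x_0=\ast$, $x_1=\lm$ and $x_i=\blank$ for large $i$, and an undecidable subset of \emph{halting} inputs,
\end{itemize}
such that the following hold.
\begin{enumerate}
\item If $x$ is halting, then for all large $L$ there is $\Psi:\Sigma^{\Z/L}\to k$ such that $\Psi_{r,i}=0$ for $(r,i)\neq(0,0)$, and $\Psi_{0,0}$ is the characteristic function of the single word $(x_2,\ldots,x_{L-1})$.
\item If the input $x$ is not halting and $x_i=\blank$ for all $i\geq L$, then every $\Psi$ with $\Psi_{r,i}=0$ for all $r\neq0$ and all $i$ vanishes at $(x_0,\ldots,x_{L-1})$.
\end{enumerate}
\end{prop}

We fix these data and put $d_0=2n_0$. From now on $d\geq d_0$.

\section{The Fibres}\label{fibres}
In this section we choose $\rho$ and $e$ so that \eqref{fibre} tests an input on a cyclic tape of length $L$.

\subsection{The Choice of $\rho$}\label{choice}
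Choose an injection $g:\Sigma\to\{2^i-1:i\geq0\}$ with $g(\blank)=0$ and $g(\ast)=1$, and let $G$ be its maximum. Then
\begin{equation}\label{sidon}
g(\alpha')-g(\alpha)=g(\beta')-g(\beta)\neq0\quad\Longrightarrow\quad\alpha=\beta,\ \alpha'=\beta'.
\end{equation}
Choose an integer $D\equiv1\pmod d$ with $D>2d(G+1)$. The \emph{position} of the letter $\alpha$ in cell $i\in\Z$ is
$$j(i,\alpha)=iD+d\,g(\alpha).$$
Note that $j(i,\alpha)\equiv i\pmod d$. Write $\lambda_r=\sum\lambda_{r,\alpha}\alpha$ and $\mu_r=\sum\mu_{r,\alpha}\alpha$, and collect all the pairs in one polynomial
$$\varphi=\sum_f\varphi_fT^f=\sum_{r=0}^{n_0-1}T^{2r}\sum_{\alpha\in\Sigma}\left(\lambda_{r,\alpha}T^{j(0,\alpha)}+\mu_{r,\alpha}T^{j(1,\alpha)}\right)\in\F_p[T].$$
Every exponent has the form $f=2r+j(\epsilon,\alpha)$ with $\epsilon\in\{0,1\}$. Since $2n_0\leq d$, the class $2r+\epsilon$ of $f$ modulo $d$ determines $r$ and $\epsilon$. So no terms cancel, and we may call $r$ the \emph{index} of $f$. The degree $m$ of $\varphi$ is less than $2D$, and $\varphi_d\neq0$.

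\begin{lemma}\label{align}
Let $\nu\in\Z$. Suppose that the numbers $\nu+f$, with $f$ an exponent of $\varphi$, include positions in two different cells. Then $\nu=iD-2r$ for some $i\in\Z$ and $0\leq r<n_0$, and $\nu+f$ is a position only when $f$ has index $r$.
\end{lemma}
\begin{proof}
Let $\nu+f=j(i,\beta)$ and $\nu+f'=j(i',\beta')$, where $f=2r+j(\epsilon,\alpha)$ and $f'=2r'+j(\epsilon',\alpha')$. Subtraction gives
$$(i'-i-\epsilon'+\epsilon)D=2(r'-r)+d\left(g(\alpha')-g(\alpha)-g(\beta')+g(\beta)\right).$$
The right side has absolute value less than $D$, so both sides vanish. Reducing modulo $d$ gives $r=r'$. Thus all exponents $f$ for which $\nu+f$ is a position have the same index. If $i<i'$, then $\epsilon=0$ and $\epsilon'=1$, so $\alpha$ occurs in $\lambda_r$ and $\alpha'$ occurs in $\mu_r$. Hence $\alpha\neq\alpha'$, and \eqref{sidon} gives $\alpha=\beta$, that is, $\nu=iD-2r$.
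\end{proof}

Put $\chi=\sum_f\varphi_f\tau^{m-f}\in R$. It has coefficients in $\F_p$, nonzero constant term, and degree between $m-d$ and $m$. Let $\zeta$ be a generator of $k^*$, and write $\zeta_h=\zeta^{p^h}$ for $h\in\Z/d$.

The additive map $(A,B)\mapsto\chi A+\zeta\chi B$ sends the $|k|^{2m+2}$ pairs of elements of $R$ of degree at most $m$ into a set with $|k|^{2m+1}$ elements. So there is a nonzero such pair with
\begin{equation}\label{ore}
\chi A+\zeta\chi B=0.
\end{equation}
Then $A$ and $B$ are nonzero, and have equal degrees and equal orders. After cancelling a power of $\tau$ on the right and multiplying on the right by a constant, we may assume that $A$ has constant term $-1$. Put $\psi=\chi B$. Its constant term is nonzero, so $\tau$ permutes the finite set $R/R\psi$. We can therefore fix a positive multiple $L_0$ of $d(p-1)$ with $\tau^{L_0}-1\in R\psi$. We also fix $P>4m+6$.

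For the rest of this section, $L$ is a positive multiple of $L_0$, and $s=LD$. Define $A',B'\in R$ by $\tau A'=A+1$ and $\tau B'=B\tau$, and take
$$\rho=\rho_L=A'+B'\tau^{s-1},\qquad\text{so that}\qquad c=A+B\tau^s,\quad N=s+\deg B.$$
As $\rho$ has at most $2m+1$ nonzero coefficients, Proposition \ref{points} applies to it. The element $\tau^s$ is central, so \eqref{ore} gives
\begin{equation}\label{factor}
\chi c=(\tau^s-\zeta)\psi.
\end{equation}
Since the norm of $\zeta$ lies in $\F_p^*$ and $d(p-1)$ divides $L$, we also have
\begin{equation}\label{norm}
\prod_{i=0}^{L-1}\zeta_{\nu+i}=1\qquad(\nu\in\Z).
\end{equation}

\subsection{The Module $M$}\label{module}
Let $U=\tau^s$, which acts $k$-linearly on $M$ and on $\Sym M$. Let $w_0\in M$ be the class of $\psi$, and put $w_j=\tau^jw_0$ for $j\in\Z$. By \eqref{factor},
$$w_{j+s}=Uw_j=\zeta_jw_j.$$
Let $M'$ be the span of the $w_j$, and let $M_*$ be the kernel of $U-1$ on $M$.

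\begin{lemma}\label{structure}
We have $M=M'\oplus M_*$, and $w_0,\ldots,w_{s-1}$ is a basis of $M'$. Moreover $\ell(w_{s-h})=\varphi_{m-h}$ for $0\leq h<s$, where $\varphi_f=0$ for $f<0$.
\end{lemma}
\begin{proof}
The operator $U$ is the identity on $M/M'=R/(R\psi+Rc)$, because $\tau^s-1\in R\psi$. The space $M'$ is spanned by eigenvectors of $U$ with eigenvalues different from $1$. This gives the direct sum.

Next, $A+B=c-B(\tau^s-1)$ lies in $R\psi+Rc$, and it is nonzero because $\chi(A+B)=(1-\zeta)\psi$. Hence $\dim M/M'\leq\deg B=N-s$. The $s$ vectors $w_0,\ldots,w_{s-1}$ span $M'$, so they form a basis.

Finally, in the twisted Laurent ring write $\tau^{-h}\chi=\chi^++\chi^-$, where $\chi^+\in R$ and $\chi^-$ involves only negative powers of $\tau$. By \eqref{factor},
$$\tau^{s-h}\psi-\chi^+c=\chi^-c+\tau^{-h}\zeta\psi.$$
The left side lies in $R$. The right side has degree less than $N$, since $\deg\psi\leq m+\deg B<N$. So this is the remainder of $\tau^{s-h}\psi$ modulo $Rc$. From the left side, its constant term equals that of $\chi^+$, which is $\varphi_{m-h}$.
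\end{proof}

For $j\in\Z$, let $\gamma_j$ be the functional on $M$ with $\gamma_j(w_j)=1$ which vanishes on $M_*$ and on every $w_{j'}$ with $j'\not\equiv j\pmod s$. Thus $\gamma_{j+s}=\zeta_j^{-1}\gamma_j$. For $\nu\in\Z$, define the $k$-linear functional $\ell_\nu=\tau^{-(s-m-\nu)}\circ\ell\circ\tau^{s-m-\nu}$. Then
\begin{equation}\label{conj}
\partial_\ell^{(j)}\circ\tau^{s-m-\nu}=\tau^{s-m-\nu}\circ\partial_{\ell_\nu}^{(j)},
\end{equation}
and Lemma \ref{structure} gives
\begin{equation}\label{ellnu}
\ell_\nu=\ell_\nu^*+\sum_f\varphi_f\gamma_{\nu+f},\qquad\text{where }\ell_\nu^*(M')=0.
\end{equation}

We use $w_0,\ldots,w_{s-1}$ and a basis of $M_*$ as variables for $\Sym M$. To a word $y$ defined on some of the cells $0,\ldots,L-1$ we attach the monomial $W_y=\prod_iw_{j(i,y_i)}$, the product being over those cells. For $i\in\Z$, put
$$\lambda_r[i]=\sum_\alpha\lambda_{r,\alpha}\gamma_{j(i,\alpha)},\qquad \mu_r[i]=\sum_\alpha\mu_{r,\alpha}\gamma_{j(i,\alpha)},\qquad \Delta_{r,i}=\partial_{\lambda_r[i]}\,\partial_{\mu_r[i+1]}.$$

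\begin{lemma}\label{coeff}
Let $Y\in\Sym M$, and let $\Psi(y)$ be the coefficient of $W_y$ in $Y$, for $y\in\Sigma^{\Z/L}$. For a word $y'$ on the cells other than $i$ and $i+1$ modulo $L$, the coefficient of $W_{y'}$ in $\Delta_{r,i}Y$ is $\Psi_{r,i}(y')$ times a nonzero constant.
\end{lemma}
\begin{proof}
Changing $i$ by $L$ multiplies $\lambda_r[i]$ and $\mu_r[i]$ by nonzero constants, so we may take both cells in the range $0,\ldots,L-1$. Then the $\partial_{\gamma_j}$ involved are partial derivatives in variables belonging to two different cells, and these variables do not occur in $W_{y'}$.
\end{proof}

\subsection{The Simulation}\label{simulation}
For an input $x$, define the positive integer
$$n(x,L)=\sum_{i=2}^{L-1}P^{iD-m-1}+\sum_{i\geq2}P^{iD-m-1}\left(P^{d\,g(x_i)}-1\right).$$
The second sum is finite and does not depend on $L$.

\begin{prop}\label{simul}
Let $x$ be an input, and consider \eqref{fibre} with $\rho=\rho_L$ and $e=\kappa\,\psi(t)^{n(x,L)}$, where $\kappa\in k^*$.
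\begin{enumerate}
\item If $x$ is halting, there is a solution in $K^2$ for all large multiples $L$ of $L_0$ and all $\kappa$.
\item If $x$ is not halting, there is no solution in $K^2$ for any $L$ and $\kappa$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that $x_i\neq\blank$ for some $i\geq L$. Then $n(x,L)\geq P^{s-m-1}(P^d-1)$, while $\psi(t)$ has degree at least $P^{m-d+N-s}$. Hence $\deg e\geq P^{N-1}/2\geq3P^{N-2}$, and there is no solution by Proposition \ref{points}(1). So in both parts we may assume $x_i=\blank$ for $i\geq L$. Then $e=\ev(E)$, where
$$E=\kappa\prod_{i=2}^{L-1}\left[\tau^{j(i,x_i)-m-1}\psi\right].$$
Each variable occurs in at most $\deg\psi+1\leq2m+1$ factors, so $E$ is reduced. The variables which occur have subscripts at most $s-D+dG-1+\deg B\leq N-2$. By Proposition \ref{points}(2), we have to decide whether \eqref{system} has a solution. Put $x'=(x_2,\ldots,x_{L-1})$. In $\Sym M$, the element $\tau E$ is a nonzero constant multiple of $\tau^{-m}W_{x'}$.

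(1) Take $\Psi$ from Proposition \ref{words}(1), and put $Y_0=\sum_y\Psi(y)W_y$. By \eqref{norm}, $UY_0=Y_0$. Hence for every $\kappa'\in k^*$ the element
$$Y=\sum_{\nu=0}^{s-1}\tau^{s-m-\nu}(\kappa'Y_0)$$
is $\tau$-invariant. We compute $\partial_{\ell_\nu}^{(j)}Y_0$ for $j\geq2$ and $0\leq\nu<s$, using \eqref{ellnu}. Every monomial of $Y_0$ has exactly one factor from each cell. If the numbers $\nu+f$ include positions in at most one cell, then $\ell_\nu$ is nonzero on at most one factor of each monomial, and the derivative is zero. Otherwise Lemma \ref{align} gives $\nu=iD-2r$, and shows that $\ell_\nu$ agrees with $\lambda_r[i]+\mu_r[i+1]$ on the variables of $Y_0$. The derivative is then zero for $j\geq3$, and equals $\Delta_{r,i}Y_0$ for $j=2$.

The polynomial $\Delta_{r,i}Y_0$ involves only the monomials $W_{y'}$ of Lemma \ref{coeff}. By the choice of $\Psi$ it vanishes unless $r=0$ and $L\mid i$, which means $\nu=0$. For $\nu=0$ we obtain $\Delta_{0,0}Y_0=W_{x'}$. Thus \eqref{conj} gives $\partial_\ell^{(j)}Y=0$ for $j\geq3$, and
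$$\partial_\ell^{(2)}Y=\tau^{s-m}(\kappa'W_{x'}).$$
As $W_{x'}$ is an eigenvector of $U$, this equals $\tau E$ for a suitable $\kappa'$.

(2) Suppose $Y$ satisfies \eqref{system}. By \eqref{conj}, for every $\nu\in\Z$ we have
$$\partial^{(2)}_{\ell_\nu}Y=E_\nu,\qquad\text{where }E_\nu=\tau^{\nu+m+1-s}E.$$
Here $E_\nu$ is a nonzero multiple of $\tau^\nu W_{x'}$. By \eqref{norm}, $U$ acts on it by $\prod_{i=2}^{L-1}\zeta_{\nu+i}=(\zeta_\nu\zeta_{\nu+1})^{-1}$. For $h\in\Z/d$, let $\ell_{\nu,h}$ be the sum of the terms $\varphi_f\gamma_{\nu+f}$ with $\nu+f\equiv h\pmod d$. Then for all $n\in\Z$,
$$\ell_{\nu-ns}=\ell_\nu\circ U^n=\ell_\nu^*+\sum_h\zeta_h^n\,\ell_{\nu,h},\qquad E_{\nu-ns}=(\zeta_\nu\zeta_{\nu+1})^nE_\nu.$$
Expand the identity $\partial^{(2)}_{\ell_{\nu-ns}}Y=E_{\nu-ns}$ by \eqref{polar}. It becomes a linear relation among the characters $n\mapsto\theta^n$, where $\theta$ is $1$, some $\zeta_h$, or some $\zeta_h\zeta_{h'}$.

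The element $\zeta$ has order $p^d-1$, and $d\geq4$. The least nonnegative residue modulo $p^d-1$ of a sum of at most two powers of $p$ has two nonzero digits in base $p$ only if the sum is $p^h+p^{h'}$ with $h\not\equiv h'\pmod d$, and then these digits determine $\{h,h'\}$. Therefore $\zeta_h\zeta_{h+1}$ arises only from the pair $\{h,h+1\}$. By the independence of characters,
$$\partial_{\ell_{\nu,h}}\partial_{\ell_{\nu,h+1}}Y=\begin{cases}E_\nu&\text{if }h\equiv\nu\pmod d,\\0&\text{otherwise.}\end{cases}$$

Take $\nu=iD-2r$ and $h=i$. The definition of $\varphi$ gives $\ell_{\nu,i}=\lambda_r[i]$ and $\ell_{\nu,i+1}=\mu_r[i+1]$, and $h\equiv\nu$ only if $r=0$. So $\Delta_{r,i}Y=0$ for all $r\neq0$ and all $i$, while $\Delta_{0,0}Y$ is a nonzero multiple of $W_{x'}$. Let $\Psi(y)$ be the coefficient of $W_y$ in $Y$. By Lemma \ref{coeff}, $\Psi_{r,i}=0$ for $r\neq0$, and $\Psi(x_0,\ldots,x_{L-1})=\Psi_{0,0}(x')\neq0$. This contradicts Proposition \ref{words}(2).
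\end{proof}

\section{The Surfaces}\label{surfaces}
It remains to make the length $L$ vary over the rational points of a curve. That Frobenius orbits are Diophantine is a basic step in \cite{Phe,Vid,Shl,Eis}. We need a description by a single curve, and use one of Kummer type, in the spirit of \cite{Pas}. The proof is in Subsection \ref{pforbit}.

\begin{lemma}\label{orbit}
Let $q\geq3$ be a power of $|k|$. For every sufficiently large finite set $\mathcal H$ of monic irreducible polynomials over $k$, the elements $v\in K$ satisfying
\begin{equation}\label{kummer}
h(v)\in h(t)\cdot(K^*)^{q-1}
\end{equation}
for all $h\in\mathcal H$ are exactly the $t^{q^i}$ with $i\geq0$.
\end{lemma}

Here ``sufficiently large'' means containing a certain finite set. Put $Q=P^D$ and $q=Q^{L_0}$. Choose $\mathcal H$ as in the lemma, containing the irreducible factors of the separable polynomial $\psi(T)$. We also require it to contain two polynomials $h_1\neq h_2$ of equal degree such that $h_1(t)$ and $h_2(t)$ have only simple zeros in $K$. Let $C^0$ be the affine curve
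$$h(t)\,z_h^{q-1}=h(v)\qquad(h\in\mathcal H)$$
with coordinates $v$ and $z_h$. The $h$ are separable and pairwise coprime, so $C^0$ is smooth, and it is geometrically integral by Kummer theory. It becomes constant over a separable extension of $K$, so it has a smooth projective model $C$.

\begin{lemma}\label{base}
We have $C(K)=C^0(K)$, and the values of $v$ on this set are exactly the $t^{q^i}$ with $i\geq0$.
\end{lemma}
\begin{proof}
At a rational point with $v=\infty$, the value of $z_{h_1}/z_{h_2}$ would be a $(q-1)$-th root of $h_2(t)/h_1(t)$. This is impossible, as that function has a simple zero. At a rational point with $v\in k$, one of $h_1(v),h_2(v)$ would be a nonzero constant, which is impossible for the same reason. At any other rational point all $h(v)$ are nonzero, and Lemma \ref{orbit} applies.
\end{proof}

{\it Proof of Theorem \ref{main}.}
Define regular functions on $C^0$ by
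$$\eta=\prod_{h\mid\psi(T)}z_h^{(q-1)/(Q-1)},\qquad \xi=\eta^{q/P^{m+1}},\qquad \varrho=A'(t)+B'(v^{q/P}).$$
Thus $\eta^{Q-1}=\psi(v)/\psi(t)$. Let $\mathcal X\subset\mathbb A^1\times C^0\times\mathbb A^2$ be given by
\begin{equation}\label{surface}
y_0^P+t\,y_1^P+t^2(a\xi)^P=y_0+\varrho\,y_1+\varrho^2a\xi,
\end{equation}
where $a$ is the coordinate on $\mathbb A^1$. Forgetting $y_0$ is finite and \'etale, so $\mathcal X\to\mathbb A^1$ is smooth and affine of relative dimension two. Over $\overline K$, the substitution $y=y_0+t^{1/P}y_1$ makes \eqref{surface} linear in $y_1$, with the nonzero coefficient $\varrho-t^{1/P}$. So the geometric generic fibre of the smooth map $X_a\to C^0$ is an affine line, and $X_a$ is geometrically integral.

For an input $x$, put $a_x=\psi(t)^{n(x,L_0)}$, which is computable from $x$. Take a point of $C^0(K)$ with $v=t^{q^i}$, and let $L=(i+1)L_0$. Then $v^{q/P}=t^{P^{LD-1}}$, so $\varrho$ takes the value $\rho_L(t)$. Also $\eta^{Q-1}=\psi(t)^{q^i-1}$, and the roots of unity of $K$ lie in $k$. Hence $\xi$ is an element of $k^*$ times the power of $\psi(t)$ with exponent
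$$\frac q{P^{m+1}}\cdot\frac{q^i-1}{Q-1}=\sum_{j=L_0}^{L-1}P^{jD-m-1}=n(x,L)-n(x,L_0).$$
The fibre of $X_{a_x}$ over this point is therefore the curve of Proposition \ref{simul}. By Lemma \ref{base}, if $x$ is not halting then $X_{a_x}(K)$ is empty. If $x$ is halting, then $X_{a_x}$ has rational points with infinitely many values of $v$. This proves (1).

For (2), let $X_a'$ be the closure of $X_a$ in $C\times\mathbb P^2$. A rational point of $X_a'\setminus X_a$ would lie over $C^0$, by Lemma \ref{base}. It would then give a nonzero solution of $y_0^P+ty_1^P=0$, contradicting $t\notin K^p$. By Lipman's theorem \cite{Lip}, alternately normalizing and blowing up the singular points leads in finitely many steps to a regular projective surface $\overline X_a\to X_a'$. These steps are effective, as $K$ is finitely generated over a finite field, and they do not change $X_a$. Hence $\overline X_a(K)=X_a(K)$.\qed

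\medskip
{\it Proof of Corollary \ref{three}.}
The coordinate ring of $\mathcal X$ is free of some rank $n$ over $K[a,v,y_1]$. Let $\Phi(a,v,y_1,\Theta)$ be the characteristic polynomial of $\theta=y_0+\sum_hz_h$.

Over a point $(a,v,y_1)\in K^3$ at which no $h(v)$ vanishes, the fibre of $\mathcal X$ is \'etale. Its geometric points are permuted simply transitively by the maps $y_0\mapsto y_0+\alpha$, $z_h\mapsto\omega_hz_h$, where $\alpha\in\F_P$ and $\omega_h^{q-1}=1$. A nontrivial map of this kind changes $\theta$ by $\alpha+\sum_h(\omega_h-1)z_h$. This is a nonzero function on $C^0_{\overline K}$, since $1$ and the $z_h$ are linearly independent. Choose a nonzero $\beta\in K[v]$, divisible by every $h\in\mathcal H$, which vanishes at all zeros of these finitely many functions. If $\beta(v)\neq0$, then $\theta$ is a Galois-equivariant bijection from the geometric fibre to the set of roots of $\Phi(a,v,y_1,\Theta)$. So the roots in $K$ correspond to the rational points of the fibre. Put
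$$F(T,x,y,z)=(z\beta(x))^n\,\Phi\!\left(T,x,y,\frac1{z\beta(x)}\right).$$
This is a polynomial, and it takes the value $1$ when $z\beta(x)=0$. Thus every zero of $F(a,x,y,z)$ in $K^3$ gives a point of $X_a(K)$. Conversely, if $a$ comes from a halting input, then $X_a$ has a rational point with $\beta(v)\neq0$. Replacing $y_0$ by $y_0+1$ if necessary, we may assume $\theta\neq0$ there, and we obtain a zero of $F$. An algorithm as in the statement would therefore decide which inputs are halting.\qed

\medskip
{\it Proof of Corollary \ref{noobs}.}
The set of $a$ with $X_a(K)\neq\emptyset$ is recursively enumerable. If $\overline X_a$ belonged to $\mathcal O$ for all but finitely many of the other $a$, its complement would be recursively enumerable too, contrary to Theorem \ref{main}.

For the last assertion we recall the standard reason why an empty Brauer set can be recognized. Let $V$ be a regular projective surface. Its Brauer classes are represented by Azumaya algebras \cite{Gro}. If its Brauer set is empty, then by compactness no adelic point is orthogonal to some finite list $\mathcal A_1,\ldots,\mathcal A_r$, of degrees dividing an integer $n$. Given such a list, spread out $V$ and the $\mathcal A_i$ away from a finite set of places. There are finitely many tuples $(B_i)$ of $n$-torsion classes in $\Br K$ which are locally trivial outside that set. For each tuple, form the fibre product over $V$ of the Severi-Brauer schemes of the $\mathcal A_i\otimes B_i^{\mathrm{op}}$. By class field theory, an adelic point is orthogonal to the list exactly when it lifts to one of these projective varieties. So no adelic point is orthogonal to the list exactly when each of them lacks a point over some $K_v$, and this is witnessed by an insoluble congruence. A search through all such finite data enumerates the surfaces with empty Brauer set.\qed

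\section{The proofs of key intermediate results}\label{pfkey}

\subsection{The proof of Proposition \ref{points}}\label{pfpoints}
Suppose first that $E$ is as in (2) and that $Y$ satisfies \eqref{system}. Regard $Y$ as an element of $k[t_0,\ldots,t_{N-1}]$. It has degree at most two in $t_0$, so
$$Y=\tau Y_0+t_0\,\tau Y_1+t_0^2\,\tau Y_2,\qquad Y_i\in k[t_0,\ldots,t_{N-2}],\quad Y_2=E.$$
Put $Y'=Y_0+[\rho]Y_1+[\rho]^2Y_2$. In $\Sym M$ we have $\tau[\rho]=t_0$, hence $\tau Y'=Y=\tau Y$, hence $Y'=Y$. Both lie in $k[t_0,\ldots,t_{N-1}]$, so they are equal in $S$. Applying $\ev$ shows that $(\ev Y_0,\ev Y_1)$ solves \eqref{fibre}.

Now let $e\in k[t]$ be arbitrary, and let $(y_0,y_1)\in K^2$ solve \eqref{fibre}. The trace from $K$ to $k(t)$ commutes with $P$-th powers. Taking traces and dividing by $[K:k(t)]$, we may assume $y_0,y_1\in k(t)$.

We claim that $y_0,y_1\in k[t]$. Otherwise, at some $\alpha\in\overline k$ the minimum of their orders is a negative integer $-b$. In
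$$y_0^P+ty_1^P=(y_0+\alpha^{1/P}y_1)^P+(t-\alpha)y_1^P$$
the two summands cannot cancel, since their orders differ modulo $P$. So the sum has order at most $1-Pb<-b$. All other terms of \eqref{fibre} have order at least $-b$, a contradiction.

Put $y_2=e$, and let $y$ be the common value of the two sides of \eqref{fibre}:
\begin{equation}\label{twosides}
y=y_0^P+t\,y_1^P+t^2y_2^P=y_0+\rho(t)y_1+\rho(t)^2y_2.
\end{equation}
The first expression gives $\deg y_i\leq(\deg y)/P$. The second then gives $\deg y\leq2P^{N-1}+(\deg y)/P$. Therefore
$$\deg y_i\leq\frac{2P^{N-1}}{P-1}<3P^{N-2},$$
which proves (1).

To lift \eqref{twosides} to $S$, we must show that no carries occur among the exponents. For $f\in k[t]$, let $\delta_j(f)$ be the largest $j$-th digit in base $P$ of an exponent of $f$, with $\delta_j(0)=0$. Write $\rho=\sum\rho_i\tau^i$ and $\rho(t)=\rho_{N-1}t^{P^{N-1}}+\sigma$, so that $\deg\sigma\leq P^{N-2}$. Then
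$$y=u_0+\rho_{N-1}t^{P^{N-1}}u_1+\rho_{N-1}^2t^{2P^{N-1}}u_2,$$
where $u_0=y_0+\sigma y_1+\sigma^2y_2$, $u_1=y_1+2\sigma y_2$ and $u_2=y_2$. These have degree less than $5P^{N-2}\leq P^{N-1}$, so $\delta_j(u_i)\leq\delta_j(y)$ for all $j$. In the other direction,
$$y_2=u_2,\qquad y_1=u_1-2\sigma u_2,\qquad y_0=u_0-\sigma u_1+\sigma^2u_2.$$
Thus each exponent of $y_0$, $y_1$ or $y_2$ is an exponent of $u_0$, $u_1$ or $u_2$ plus at most two powers $P^i$ with $\rho_i\neq0$.

Let $b_j=2+2\,\#\{i<j:\rho_i\neq0\}$, so that $b_j+2<P$. We prove $\delta_j(y)\leq b_j$ by induction. For $j=0$ it follows from the first expression in \eqref{twosides}. Suppose it holds for the digits $0,\ldots,j$. Then adding at most two powers of $P$ to an exponent of $u_0$, $u_1$ or $u_2$ causes no carry in these digits. Hence $\delta_j(y_i)\leq b_{j+1}$ for $i=0,1,2$. The first expression in \eqref{twosides} gives $\delta_{j+1}(y)=\max_i\delta_j(y_i)$, which completes the induction.

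Let $Y_i\in k[t_0,\ldots,t_{N-2}]$ be the reduced element with $\ev Y_i=y_i$. We have shown that it has degree at most $2n+2$ in each variable. So $\sum_it_0^i\,\tau Y_i$ and $\sum_i[\rho]^iY_i$ are both reduced. They have the same image $y$, hence they are the same element $Y\in k[t_0,\ldots,t_{N-1}]$. Since $\tau[\rho]=t_0$ in $\Sym M$, we get $\tau Y=Y$ there. In the situation of (2) we have $Y_2=E$, and the first expression for $Y$ gives the rest of \eqref{system}.\qed

\subsection{The proof of Proposition \ref{words}}\label{pfwords}
The argument adapts Post's treatment of the word problem \cite{Post}. Fix a deterministic Turing machine with tape cells $1,2,\ldots$, tape alphabet $\Gamma\ni\blank,\lm$, and initial state $\sigma_0$. It starts at cell $1$, on a tape containing $\lm$, then a binary word, then blanks. Its head moves by one cell at each step and never leaves the tape. We choose it so that its halting problem is undecidable and so that it visits every cell whenever it does not halt; a universal machine with a step counter will do. An input is such an initial tape $x_1,x_2,\ldots$ preceded by $x_0=\ast$.

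Let $\Sigma_0$ consist of the \emph{passive} letters $\#$, $a$, $(a,b)$ and the \emph{active} letters $\ast$, $\circ$, $\hat a$, $(a,b,\sigma)$, where $a,b\in\Gamma$ and $\sigma$ is a state. The letters $\#,\ast,\circ$ have \emph{label} $\#$, and the others have label $a$. We take the rules
$$\ast\,a\to\#\,\hat a,\qquad \hat a\,b\to(a,a)\,\hat b,\qquad \hat a\,\#\to(a,a)\,\circ,\qquad \circ\,(a,a)\to\#\,(a,a,\sigma_0).$$
If the machine, reading $b$ in state $\sigma$, writes $b''$ and enters state $\sigma'$, we also take the first or the second of
\begin{align*}
(a,b,\sigma)\,(a',b')&\to(a,b'')\,(a',b',\sigma'),\\
(a',b')\,(a,b,\sigma)&\to(a',b',\sigma')\,(a,b''),
\end{align*}
according as it moves right or left. If it moves right, we call $((a,b,\sigma),\#)$ an \emph{overflow pair}.

These rules preserve the label of each cell, and each side of a rule has exactly one active letter. A cyclic word with exactly one active letter has at most one successor. Hence two such words are equivalent, for the equivalence relation generated by the rules, exactly when their forward orbits meet.

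Let $x$ be an input with $x_i=\blank$ for $i\geq L$. Put $\mathbf x=(x_0,\ldots,x_{L-1})$, and let $\mathcal C\subset\Sigma_0^{\Z/L}$ be its equivalence class. The orbit of $\mathbf x$ sweeps once around the tape and then follows the machine. If $x$ is not halting, it reaches a word containing an overflow pair.

Suppose $x$ is halting and $L$ is large. The orbit of $\mathbf x$ ends in a word whose active letter $(a,b,\sigma)$ has no instruction, and the orbit of every member of $\mathcal C$ ends in that same word. A member of $\mathcal C$ containing an overflow pair would be a different word without a successor, so there is none. Now let a member of $\mathcal C$ contain $\ast$. By the labels, this letter is in cell $0$. The orbit reaches a letter $(a,b,\sigma)$ only if the sweep is completed, which requires the letters in cells $1,\ldots,L-1$ to lie in $\Gamma$. They are then determined by their labels. So $\mathbf x$ is the only member of $\mathcal C$ containing $\ast$.

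We next split each rule into moves that change one letter, by a standard device from the theory of context-sensitive grammars (compare \cite{Kur}). For a rule $\pi:\alpha\beta\to\alpha'\beta'$, introduce new letters $\pi^-,\pi^+$ and the moves
\begin{equation}\label{moves}
\alpha\beta\ \leftrightarrow\ \pi^-\beta\ \leftrightarrow\ \pi^-\pi^+\ \leftrightarrow\ \alpha'\pi^+\ \leftrightarrow\ \alpha'\beta'.
\end{equation}
Let $\Sigma$ be the enlarged alphabet. The list $(\lambda_r,\mu_r)$ consists of $(\ast,\lm)$, the overflow pairs, and, for each $\pi$, the four pairs
$$(\alpha-\pi^-,\ \beta),\qquad(\pi^-,\ \beta-\pi^+),\qquad(\pi^--\alpha',\ \pi^+),\qquad(\alpha',\ \pi^+-\beta').$$
No letter occurs in both entries of a pair, since $\alpha\neq\beta$ and $\alpha'\neq\beta'$. The conditions $\Psi_{r,i}=0$ for all $r\neq0$ and all $i$ say that $\Psi$ is invariant under the moves \eqref{moves} and vanishes on words containing an overflow pair. This proves (2).

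For (1), define $\theta:\Sigma^{\Z/L}\to\Sigma_0^{\Z/L}$ as follows. Keep the letters of $\Sigma_0$ and replace $\pi^-$ by $\alpha$. Replace $\pi^+$ by $\beta$ if the preceding letter is $\pi^-$, and by $\beta'$ otherwise. The third move in \eqref{moves} changes the image under $\theta$ by the rule $\pi$, and the other three do not change it. Hence the characteristic function $\Psi$ of $\theta^{-1}(\mathcal C)$ is invariant under the moves. It vanishes on words containing an overflow pair, because $\theta$ preserves such a pair.

Finally, suppose $\Psi(y)\neq0$ and $y$ contains $\ast$. Then $\theta(y)=\mathbf x$, so $y_0=\ast$ and all other letters of $\theta(y)$ lie in $\Gamma$. In no rule does $\alpha$ or $\beta'$ lie in $\Gamma$. So $y$ contains no letter $\pi^-$, and then no letter $\pi^+$. Thus $y=\mathbf x$, which gives the required values of $\Psi_{0,i}$ for all $i$.\qed

\subsection{The proof of Lemma \ref{orbit}}\label{pforbit}
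Since $h(v^q)=h(v)^q$, condition \eqref{kummer} holds for $v$ exactly when it holds for $v^q$. In particular, all $t^{q^i}$ satisfy it for every $h$.

Start with a finite set $\mathcal H_0$ of polynomials $h$, of total degree $n\geq5$, such that each $h(t)$ has only simple zeros. No constant $v$ satisfies \eqref{kummer} for these. It is therefore enough to consider $v\notin K^q$. Write $v=f^{p^b}$ with $f\notin K^p$ and $p^b<q$. Then $h(v)=\tilde h(f)^{p^b}$, where $\tilde h$ is obtained by taking $p^b$-th roots of the coefficients of $h$.

Suppose $v$ satisfies \eqref{kummer} for all $h\in\mathcal H_0$. View $f$ as a separable map to $\mathbb P^1$ from the curve of $K$ over $\overline k$, whose genus we denote by $g_K$. Let $Z$ be the finite set of zeros and poles of the $h(t)$. The $\tilde h$ have $n$ distinct roots in all, and every point outside $Z$ above one of them has ramification index divisible by $q-1\geq2$. The Riemann-Hurwitz formula gives
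$$2g_K-2+2\deg f\geq\frac n2\deg f-|Z|.$$
So $\deg f$ is bounded, and only finitely many $v\notin K^q$ remain. It suffices to show that each of them other than $t$ violates \eqref{kummer} for some $h$.

Suppose then that $v=f^{p^b}$ satisfies \eqref{kummer} for every $h$. Take a geometric point $z$ at which $t$ and $f$ are regular and unramified, and let $h$ be the minimal polynomial of $t(z)$ over $k$. Then $\ord_zh(v)\equiv1\pmod{q-1}$. Hence $h(v)$ vanishes at $z$, necessarily to order $p^b$. As $1\leq p^b<q$, the congruence forces $b=0$. So $v=f$, and $f(z)$ is conjugate to $t(z)$ over $k$ for all but finitely many $z$.

Consequently, apart from a bounded number of exceptions, every point over the extension of $k$ of degree $j$ is a zero of $f-t^{|k|^i}$ or of $t-f^{|k|^i}$ for some $0\leq i\leq j/2$. If $f\neq t$, all these functions are nonzero, because $f,t\notin K^p$. Together they have $O(|k|^{j/2})$ zeros, whereas the number of points is asymptotic to $|k|^j$. Hence $v=f=t$.\qed

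\end{document}
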